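# Capacity criteria for hitting probabilities with applications to nonlinear systems of stochastic wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give conditions under which the probability that a random field hits a Borel set is bounded both above and below by constant multiples of the Bessel–Riesz capacity of the set. The field need not be Gaussian or Markov. We verify these conditions for systems of $d$ stochastic wave equations in spatial dimension $k\in\{1,2,3\}$, with Lipschitz coefficients and bounded, uniformly elliptic multiplicative noise. The noise is white in time and has a Riesz covariance of exponent $\beta$ in space. In particular, a Borel set is polar for the solution if and only if its capacity of order $d-2(k+1)/(2-\beta)$ vanishes.

## 1. Introduction

By a theorem that goes back to Kakutani [15], Brownian motion hits a set with positive probability exactly when the set has positive capacity. Two-sided capacity estimates also hold for the Brownian sheet [16] and for nonlinear hyperbolic systems driven by it [6], where commuting filtrations are available. For most other random fields, the published results pair a lower bound in terms of capacity with an upper bound in terms of Hausdorff measure. See [1] for Gaussian fields and [3, 5, 7] for nonlinear heat equations. Such bounds leave sets of critical dimension undecided. For Gaussian fields, the case of a single point has been settled by covering arguments [4, 13, 23].

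Dalang and Sanz-Solé [9] obtained bounds of this type, with the index $d-2(k+1)/(2-\beta)$ on both sides, for linear systems of wave equations. They studied nonlinear systems with smooth coefficients in [10], using Malliavin calculus. There the index of the Hausdorff measure is almost optimal, but for multiplicative noise the index of the capacity is much larger than in the linear case.

The aim of this paper is to determine the hitting probabilities of these nonlinear systems up to constants. Let $k\in\{1,2,3\}$ and $\beta\in\,]0,2\wedge k[$. Let $u$ be the $\mathbb R^d$-valued mild solution, in the sense of [2], of
$$
\frac{\partial^2u}{\partial t^2}-\Delta u=\sigma(u)\dot F+b(u),\qquad u(0,x)=\frac{\partial u}{\partial t}(0,x)=0,\qquad x\in\mathbb R^k. \tag{1.1}
$$
The noise is centered and Gaussian, with
$$
E\big(\dot F^i(t,x)\dot F^j(s,y)\big)=\delta_{i,j}\,\delta(t-s)\,|x-y|^{-\beta}.
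$$
We assume throughout:

**(H)** The functions $b:\mathbb R^d\to\mathbb R^d$ and $\sigma:\mathbb R^d\to\mathbb R^{d\times d}$ are Lipschitz, $\sigma$ is bounded, and $\sigma\sigma^T\ge c\,\mathrm{Id}$ for some $c>0$.

Theorems 5.1 and 5.2 show that, for every compact set $I\subset\,]0,\infty[\,\times\mathbb R^k$ of positive Lebesgue measure and all Borel sets $A\subset[-N,N]^d$,
$$
c\operatorname{Cap}_{d-2(k+1)/(2-\beta)}(A)\le P\{u(I)\cap A\ne\varnothing\}\le C\operatorname{Cap}_{d-2(k+1)/(2-\beta)}(A). \tag{1.2}
$$
They also treat the restriction of $u$ to any affine subspace of space-time. The lower bound removes the loss in [10]. The upper bound replaces Hausdorff measure by capacity, and so identifies all polar sets.

The classical proof of a capacity upper bound restarts the process at the first hit. This does not work directly for (1.1). With $H=(2-\beta)/2$, increments over a distance $r$ have size $r^H$, whereas the noise in a time interval of length $r$ contributes only $r^{H+1/2}$. There is a second difficulty. An increment of $u$ involves $\sigma(u)$ along a whole light cone, so it cannot be approximated by freezing $\sigma(u)$ at a single point.

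In Section 2, we prove general criteria. The upper bound, Theorem 2.3, requires the value of the field at $y$ to keep an approximately Gaussian component after conditioning on the field in a *narrow cone* with vertex $y$, outside a small ball. In place of the first hit, it uses the hit in this cone that is farthest from $y$. Points with too many large oscillations are removed by a covering argument, in the spirit of Talagrand [23].

In Section 3, we deduce uniform estimates on densities from approximations by conditionally Gaussian vectors. This develops an idea of Fournier and Printems [12] and Debussche and Romito [11], which was applied to SPDEs in [22].

In Section 4, we establish the required properties of $u$. The Gaussian component comes from the noise in a thin shell around part of the backward light cone. This can be viewed as a nonlinear counterpart of the directional local nondeterminism of [17]. Section 5 contains the results on hitting probabilities. Malliavin calculus is not used. We do use the positivity of the fundamental solution, which requires $k\le3$, and the spatial stationarity of $u$.

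## 2. General results on hitting probabilities

Let $O\subset\mathbb R^m$ be bounded and open, and let $I\subset O$ be compact with positive Lebesgue measure. Let $v=\{v(x),x\in O\}$ be a continuous $\mathbb R^d$-valued process. Fix $H\in\,]0,1]$ and put
$$
\gamma=d-m/H.
$$
Let $K_\gamma(r)$ equal $r^{-\gamma}$ if $\gamma>0$, $1+\log^+(1/r)$ if $\gamma=0$, and $1$ if $\gamma<0$. Set
$$
\mathcal E_\gamma(\mu)=\iint K_\gamma(|z-z'|)\,\mu(dz)\mu(dz'),\qquad \operatorname{Cap}_\gamma(A)=\Big[\inf_\mu\mathcal E_\gamma(\mu)\Big]^{-1},
$$
where the infimum is over probability measures on $A$.

Capacity is continuous along decreasing sequences of compact sets. For Borel $A$, both $\operatorname{Cap}_\gamma(A)$ and $P\{v(I)\cap A\ne\varnothing\}$ are the suprema of their values on compact subsets of $A$, the latter by Choquet's theorem. It is therefore enough to prove our bounds for compact sets.

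We write $B_r(x)$ for a ball, $\operatorname{av}$ for an average with respect to Lebesgue measure, and $\|\cdot\|_M$ for the norm of $L^M(P)$. An estimate involving $M$ is asserted for every $M\in[2,\infty[$. Its constants may depend on $M$, but its exponents do not, unless this is indicated. All $\sigma$-fields are completed. We fix a smooth even probability density $\phi$ supported in the unit ball of $\mathbb R^d$, and let $\phi_\delta=\delta^{-d}\phi(\cdot/\delta)$.

We start with the lower bound. This is the second moment argument of [9, Theorem 2.1], with polynomial decay in place of Gaussian decay, as in [10].

**Theorem 2.1.** *Fix $N>0$ and assume the following.*

1. *The densities of $v(x)$, $x\in I$, exist and have a common positive lower bound on $[-N-1,N+1]^d$.*
2. *For distinct $x,y\in I$ and Borel functions $f_1,f_2\ge0$,*
$$
E[f_1(v(x))f_2(v(y))]\le C\iint\frac{f_1(z_1)f_2(z_2)}{(|x-y|^H+|z_1-z_2|)^d}\,dz_1dz_2 .
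$$

*Then $P\{v(I)\cap A\neq\varnothing\}\ge c\operatorname{Cap}_\gamma(A)$ for all Borel sets $A\subset[-N,N]^d$.*

*Proof.* Let $A$ be compact, let $\mu$ be a probability measure on $A$, and put $J_\delta=\int_I(\mu*\phi_\delta)(v(x))\,dx$ for $\delta<1$. By (1), $EJ_\delta\ge c$. Polar coordinates give
$$
\int_I\int_I(|x-y|^H+a)^{-d}\,dx\,dy\le CK_\gamma(a),
$$
so $EJ_\delta^2\le C\mathcal E_\gamma(\mu*\phi_\delta)$ by (2).

Since $\gamma<d$, we have $(K_\gamma(|\cdot|)*\phi_\delta*\phi_\delta)(z)\le CK_\gamma(|z|)$, as one checks separately for $|z|\ge4\delta$ and $|z|<4\delta$. Hence $EJ_\delta^2\le C\mathcal E_\gamma(\mu)$, and the Cauchy–Schwarz inequality gives $P\{J_\delta>0\}\ge c/\mathcal E_\gamma(\mu)$. On this event, $v(I)$ comes within distance $\delta$ of $A$. Let $\delta\downarrow0$ and optimize over $\mu$. ∎

The upper bound uses the following notion.

**Definition 2.2.** Let $\mathbf Q$ be a finite measure on the sample space and let $\varepsilon\in\,]0,1]$. A random vector $X$ *splits at scale $\varepsilon$* under $\mathbf Q$, relative to a $\sigma$-field $\mathcal G$, if $X=Y+\Xi+R$, where:

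- $Y$ is $\mathcal G$-measurable;
- given $\mathcal G$, the vector $\Xi$ is centered Gaussian, and the eigenvalues of its covariance matrix lie in $[c\varepsilon^2,C\varepsilon^2]$;
- $\|R\|_{L^M(\mathbf Q)}\le C_M\varepsilon^{1+\alpha}$ for all $M$.

In a family of splittings, the positive constants $\alpha,c,C,C_M$ are required to be the same for all members. The default measure is $P$.

The first two properties persist when $\mathbf Q$ is multiplied by a $\mathcal G$-measurable density.

For a unit vector $e$, let $\mathcal C_e=\{y:|y-|y|e|\le|y|/8\}$. For a probability density $f$ on $\mathbb R^d$, define the measure
$$
P_{x,f}=f(v(x))\cdot P .
$$
Finally, let $r_n=2^{-n/H}$, and fix $n_0$ such that $4r_{n_0}<1\wedge\operatorname{dist}(I,O^c)$.

**Theorem 2.3.** *Assume the following.*

1. *The vectors $v(x)$, $x\in O$, have uniformly bounded densities.*
2. *There is a unit vector $e$ such that, for $x\in O$ and $r\in\,]0,1]$, the vector $v(x)$ splits at scale $r^H$ relative to a $\sigma$-field that contains*
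$$
\sigma\{v(x'):x'\in O\cap(x+\mathcal C_e),\ |x'-x|\ge r\}.
$$
*The first term $Y_r(x)$ of this splitting is a measurable process in $x$.*
3. *There is a constant $K$ such that, uniformly over $x\in I$ and probability densities $f$,*
$$
\|v(y)-v(y')\|_{L^M(P_{x,f})}\le Cr^{H/2}|y-y'|^{H/2}\qquad\text{for }y,y'\in B_r(x)\cap O, \tag{2.1}
$$
*and, for every finite nonempty set $S$ of integers $n\ge n_0$,*
$$
P_{x,f}\Big\{\sum_{n\in S}\xi_n(x)>K|S|\Big\}\le C|S|^{-8},\qquad \xi_n(x)=2^n\operatorname*{av}_{y\in B_{3r_n}(x)}|Y_{r_n}(y)-v(x)|. \tag{2.2}
$$

*Then $P\{v(I)\cap A\ne\varnothing\}\le C\operatorname{Cap}_\gamma(A)$ for all Borel sets $A\subset\mathbb R^d$.*

*Proof.* We may assume that $A$ is compact and nonempty. We may also assume that $\gamma\ge0$, since otherwise the capacity is $1$.

*Step 1. A dyadic equilibrium measure.* We use the comparison with dyadic energy from [20]. Let $D_n(z)$ be the half-open dyadic cube of side $2^{-n}$ containing $z$. For a probability measure $\mu$, put
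$$
\mathcal E^*(\mu)=\int\sum_{n\ge n_0}2^{n\gamma}\mu(D_n(z))\,\mu(dz).
$$
We have $K_\gamma(a)\le C+C\sum_{n\ge n_0}2^{n\gamma}1_{\{a\le2^{-n}\}}$. Also, by the Cauchy–Schwarz inequality over neighboring cubes,
$$
(\mu\otimes\mu)\{|z-z'|\le2^{-n}\}\le3^d\int\mu(D_n(z))\,\mu(dz).
$$
Therefore
$$
\mathcal E_\gamma(\mu)\le C(1+\mathcal E^*(\mu)). \tag{2.3}
$$

Fix $j\ge n_0$, and let $A_j$ be the union of the dyadic cubes of side $2^{-j}$ that meet $A$. Let $\mu$ minimize $\mathcal E^*$ among the probability measures on $A_j$ whose density is constant on each of these cubes. The energies in this finite-dimensional problem are finite because $\gamma<d$. Set
$$
\nu=\mu/\mathcal E^*(\mu),\qquad |\nu|=\nu(\mathbb R^d),\qquad w_n(z)=2^{n\gamma}\nu(D_n(z)).
$$
The function $\sum_nw_n$ is constant on each cube of $A_j$. The first-order condition for the minimum gives
$$
\sum_{n\ge n_0}w_n(z)\ge1,\qquad z\in A. \tag{2.4}
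$$

We will prove that the hitting probability is at most $C|\nu|$, with $C$ independent of $A$ and $j$. Since it is also at most $1$, (2.3) then bounds it by $C\operatorname{Cap}_\gamma(\overline{A_j})$. Letting $j\to\infty$ gives the theorem.

*Step 2. Good scales carry a fixed part of the potential.* Define $\xi_n'(x)$ like $\xi_n(x)$, but with radius $2r_n$ in place of $3r_n$. Let $K'$ be the constant in Lemma 2.4 below. We claim that, outside an event $\mathcal B$ of probability at most $C|\nu|$,
$$
\sum_{n\ge n_0}w_n(v(x))\,1_{\{\xi'_n(x)\le2K'\}}\ge\tfrac18\qquad\text{for all }x\in I\text{ with }v(x)\in A. \tag{2.5}
$$

For $l\ge0$, let
$$
S_l(z)=\{n\ge n_0:2^{-l-1}<w_n(z)\wedge1\le2^{-l}\}.
$$
This set is finite because $\nu$ has a bounded density. For $J\ge1$, let $\mathcal D_{l,J}$ be the family of cubes $D_n(z)$ for which $n$ is the $J$th smallest element of $S_l(z)$.

Since $w_{n_0},\dots,w_n$ are constant on $D_n(z)$, the cubes in $\mathcal D_{l,J}$ are disjoint. For the same reason, the first $J$ elements of $S_l(z)$ form a set $S(D)$ that depends only on the cube $D$. By the definition of $S_l$,
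$$
\sum_{D\in\mathcal D_{l,J}}\operatorname{side}(D)^\gamma\le2^{l+1}|\nu|.
$$
Let $\mathcal B$ be the union of the events $\mathcal B(D,S(D))$ of Lemma 2.4 over $l\ge0$, $J\ge2^{l/2}/8$ and $D\in\mathcal D_{l,J}$. Then
$$
P(\mathcal B)\le C|\nu|\sum_{l\ge0}2^l\sum_{J\ge2^{l/2}/8}J^{-4}\le C|\nu|.
$$

Suppose that $\mathcal B$ does not occur and that $z=v(x)\in A$. By (2.4), $\sum_n(w_n(z)\wedge1)\ge1$. The classes with $|S_l(z)|<2^{l/2}/8$ contribute at most $\frac18\sum_l2^{-l/2}<\frac12$ to this sum.

In each remaining class, the mean of $\xi'_n(x)$ is at most $K'$. At least half of its elements therefore satisfy $\xi'_n(x)\le2K'$, and these carry at least a quarter of the weight of the class. This proves (2.5).

*Step 3. The farthest hit in a cone.* Let $\mathcal Z=\{x\in I:v(x)\in A\}$. For $y\in O$, define
$$
\varrho(y)=\max\{|x-y|:x\in\mathcal Z\cap(y+\mathcal C_e)\},\qquad E_n(y)=\{r_n\le\varrho(y)\le4r_n\},
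$$
with $\max\varnothing=0$. For fixed $y$, at most three of the events $E_n(y)$ occur.

The event $E_n(y)$ is determined by the values of $v$ at the points of $y+\mathcal C_e$ at distance at least $r_n$ from $y$. By (2), $v(y)$ therefore splits under $1_{E_n(y)}\cdot P$ at every scale $\varepsilon\le2^{-n}$. Proposition 3.1 shows that $v(y)$ has a continuous density $g_{n,y}$ under this measure. By (1), $\sum_ng_{n,y}\le C$.

Estimate (3.1) now gives
$$
c\,2^{nd}E\big[\exp(-C4^n|z-Y_{r_n}(y)|^2);E_n(y)\big]\le g_{n,y}(z)+C2^{-n\alpha/4}.
$$
Sum over $n$ and integrate against $\nu(dz)\,dy$. This yields $EX\le C|\nu|$, where
$$
X=\sum_{n\ge n_0}2^{nd}\int_Ody\,1_{E_n(y)}\int\nu(dz)\exp(-C4^n|z-Y_{r_n}(y)|^2).
$$

*Step 4. Conclusion.* Suppose that $\mathcal Z\ne\varnothing$ and that $\mathcal B$ does not occur. Choose $x^*\in\mathcal Z$ maximizing $e\cdot x$. The argument is pathwise, so this choice need not be measurable. Let
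$$
V_n=\{y:x^*-y\in\mathcal C_e,\ r_n\le|x^*-y|\le2r_n\}\subset O.
$$
If $y\in V_n$ and $x\in\mathcal Z\cap(y+\mathcal C_e)$, then
$$
|x-y|\le2e\cdot(x-y)\le2e\cdot(x^*-y)\le4r_n.
$$
Thus $E_n(y)$ occurs for every $y\in V_n$.

The volume of $V_n$ is $cr_n^m$. If $\xi'_n(x^*)\le2K'$, then Markov's inequality shows that $|Y_{r_n}(y)-v(x^*)|\le C2^{-n}$ on at least half of $V_n$. In that case, the $n$th term of $X$ is at least
$$
c\,2^{nd}r_n^m\,\nu(D_n(v(x^*)))=c\,w_n(v(x^*)).
$$
By (2.5), $X\ge c$. Hence $P\{\mathcal Z\ne\varnothing\}\le P(\mathcal B)+C\,EX\le C|\nu|$. ∎

It remains to prove the covering estimate used in Step 2.

**Lemma 2.4.** *Under the hypotheses of Theorem 2.3, put $K'=2^mK+2$. Let $S$ be a finite nonempty set of integers at least $n_0$, let $n=\max S$, and let $D$ be a cube of side $2^{-n}$. There is an event $\mathcal B(D,S)$, of probability at most $C2^{-n\gamma}|S|^{-4}$, outside which*
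$$
\sum_{j\in S}\xi_j'(x)\le K'|S|\qquad\text{for all }x\in I\text{ with }v(x)\in D.
$$

*Proof.* Cover $I$ by at most $C2^{nm/H}$ balls $B_{r_n}(x_0)$ with $x_0\in I$. For one such ball, let
$$
X^*=2^n\sup_{x\in B_{r_n}(x_0)}|v(x)-v(x_0)|.
$$
The measures $P_{x_0,f}$ have bounded mass by (1). By (2.1) and Kolmogorov's criterion, $\|X^*\|_{L^M(P_{x_0,f})}\le C$.

For $x$ in this ball and $j\in S$, we have $\xi_j'(x)\le2^m\xi_j(x_0)+2^{j-n}X^*$. So if the stated inequality fails at $x$, then the event
$$
\mathcal A=\Big\{\sum_{j\in S}\xi_j(x_0)>K|S|\Big\}\cup\{X^*>|S|\}
$$
occurs. By (2.2), $P_{x_0,f}(\mathcal A)\le C|S|^{-8}$ for every $f$.

If $v(x)\in D$ and $2^i\le1+X^*<2^{i+1}$, then $v(x_0)$ lies in a fixed ball of radius $C2^{i-n}$. Let $f_i$ be the uniform density on that ball. The probability of a failure in $B_{r_n}(x_0)$ is at most
$$
C\sum_{i\ge0}2^{(i-n)d}P_{x_0,f_i}(\mathcal A)^{1/2}\,P_{x_0,f_i}\{1+X^*\ge2^i\}^{1/2}\le C2^{-nd}|S|^{-4}.
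$$
Summing over the covering completes the proof. ∎

## 3. Densities of approximately Gaussian random vectors

**Proposition 3.1.** *Let $\mathbf Q$ have mass at most $C_0$, and let $\varepsilon_0\le1$. Suppose that $X$ splits under $\mathbf Q$ at every scale $\varepsilon\le\varepsilon_0$, and let $\bar g_\varepsilon$ be the density of the corresponding vector $Y+\Xi$. Then $X$ has a continuous density $g$ under $\mathbf Q$, and*
$$
\|g\|_\infty\le C\varepsilon_0^{-d},\qquad\|g-\bar g_\varepsilon\|_\infty\le C\varepsilon^{\alpha/4}(1+\|g\|_\infty)\quad\text{for }\varepsilon\le\varepsilon_0. \tag{3.1}
$$
*The constant $C$ depends only on $d$, $C_0$ and the constants of the splittings.*

*Proof.* Let $g^\delta(z)=\int\phi_\delta(z-X)\,d\mathbf Q$. Integrating $g^\delta$ over $B_{a+\delta}(z)$ gives
$$
\mathbf Q\{|X-z|\le a\}\le Ca^d\|g^\delta\|_\infty,\qquad a\ge\delta. \tag{3.2}
$$
Fix $\varepsilon\le\varepsilon_0$. Put $\delta=\varepsilon^{1+\alpha/2}$ and $\Omega_\varepsilon=\{|R|\le\delta\varepsilon^{\alpha/4}\}$. Markov's inequality with a large $M$ gives $\mathbf Q(\Omega_\varepsilon^c)\le C\delta^d\varepsilon^\alpha$.

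Let $\delta'\in\{\delta,\delta/2\}$. On $\Omega_\varepsilon$,
$$
|\phi_{\delta'}(z-X)-\phi_{\delta'}(z-Y-\Xi)|\le C\varepsilon^{\alpha/4}\delta^{-d}1_{\{|X-z|\le2\delta\}}.
$$
By (3.2), it follows that $\|g^{\delta'}-\phi_{\delta'}*\bar g_\varepsilon\|_\infty\le C\varepsilon^{\alpha/4}(1+\|g^\delta\|_\infty)$.

The conditional probability of $\{|\Xi|\le\varepsilon\}$ is bounded below. Hence, for all $y$,
$$
\mathbf Q\{|Y-y|\le\varepsilon\}\le C\mathbf Q\{|X-y|\le3\varepsilon\}+C\mathbf Q(\Omega^c_\varepsilon)\le C\varepsilon^d(1+\|g^\delta\|_\infty).
$$
Summing over a grid of mesh comparable to $\varepsilon$, we obtain
$$
|\nabla\bar g_\varepsilon(z)|\le C\varepsilon^{-d-1}\int e^{-c|z-Y|^2/\varepsilon^2}d\mathbf Q\le C\varepsilon^{-1}(1+\|g^\delta\|_\infty).
$$
Since $\delta/\varepsilon=\varepsilon^{\alpha/2}$, these estimates give
$$
\|g^{\delta'}-\bar g_\varepsilon\|_\infty\le C\varepsilon^{\alpha/4}(1+\|g^\delta\|_\infty),\qquad\delta'\in\{\delta,\delta/2\}. \tag{3.3}
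$$

Let $\delta_j=2^{-j}\varepsilon_0^{1+\alpha/2}$, and define $\varepsilon_j$ by $\delta_j=\varepsilon_j^{1+\alpha/2}$. By (3.3),
$$
\|g^{\delta_{j+1}}-g^{\delta_j}\|_\infty\le C\varepsilon_j^{\alpha/4}(1+\|g^{\delta_j}\|_\infty). \tag{3.4}
$$
Moreover,
$$
g^{\delta_0}(z)\le C\delta_0^{-d}\big[\mathbf Q\{|Y+\Xi-z|\le2\delta_0\}+\mathbf Q(\Omega_{\varepsilon_0}^c)\big]\le C\varepsilon_0^{-d}.
$$
The $\varepsilon_j$ decrease geometrically. So (3.4) shows that the $g^{\delta_j}$ are bounded by $C\varepsilon_0^{-d}$ and converge uniformly. Their limit $g$ is a density of $X$.

For the second estimate in (3.1), start the sequence at $\varepsilon$ in place of $\varepsilon_0$. Then sum (3.3) and (3.4), using $\|g^\delta\|_\infty\le\|g\|_\infty$. ∎

## 4. Estimates on the solution of the stochastic wave equation

From now on, $H=(2-\beta)/2$. Fix $0<t_0\le1\le T$ and $\beta'\in\,]\beta,2\wedge k[$, and let $\mathcal T=[t_0,T]\times\mathbb R^k$. All space-time points belong to $[0,T]\times\mathbb R^k$.

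The fundamental solution $G(\ell,dz)$ is $\ell$ times the image under $\theta\mapsto\ell\theta$ of a probability measure $G_1$. This measure is uniform on $[-1,1]$ if $k=1$, has density $(2\pi)^{-1}(1-|\theta|^2)^{-1/2}$ on the unit disc if $k=2$, and is uniform on the unit sphere if $k=3$. Recall that
$$
\mathcal FG(\ell)(\xi)=\frac{\sin(\ell|\xi|)}{|\xi|},\qquad\iint\frac{G(\ell,dz)G(\ell,dz')}{|z-z'|^a}=C_a\ell^{2-a}\quad(0<a<2\wedge k). \tag{4.1}
$$
For $p=(t,x)$, let $G_p=G_p(s,dz)$ be the translate by $x$ of $G((t-s)^+,dz)$.

We use the standard decomposition of the noise into spatial scales. Let $\varphi\ge0$ be smooth, radial, supported in the unit ball of $\mathbb R^k$, and bounded away from zero on $B_{1/2}(0)$. Put
$$
\varphi_\rho=\rho^{-k}\varphi(\cdot/\rho),\qquad\mathfrak m(dy,d\rho)=\rho^{k-\beta-1}dy\,d\rho.
$$
By scaling, we can normalize $\varphi$ so that $\int\varphi_\rho(z-y)\varphi_\rho(z'-y)\,d\mathfrak m=|z-z'|^{-\beta}$.

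Let $W$ be an $\mathbb R^d$-valued white noise in the variables $(s,y,\rho)$, with control measure $ds\,d\mathfrak m$ and time filtration $(\mathcal F_s)$. We may take $F(\psi)=\int(\psi(s,\cdot)*\varphi_\rho)(y)\,dW$. Define
$$
\Phi_p[Z](s,y,\rho)=\int Z(s,z)\varphi_\rho(z-y)\,G_p(s,dz),\qquad\kappa_p=\Phi_p[1].
$$
Then (1.1) reads
$$
u(p)=\int\Phi_p[\sigma(u)]\,dW+\int ds\int b(u(s,z))\,G_p(s,dz). \tag{4.2}
$$
Stochastic integrals will be estimated by $\|\int\Phi\,dW\|_M^2\le C\int\|\Phi\|_M^2\,ds\,d\mathfrak m$, which follows from the Burkholder and Minkowski inequalities.

For a Borel set $\Lambda$ of triples $(s,y,\rho)$, let $u^\Lambda$ solve (4.2) with $W$ replaced by $1_{\Lambda^c}W$. Picard iteration gives existence, uniqueness and $\|u^\Lambda(p)\|_M\le C$, uniformly in $\Lambda$ and $p$. It also shows that the law of $u$ is invariant under spatial translations, and that
$$
u^\Lambda(t,x)=u(t,x)\quad\text{if }\Lambda\cap\{(s,y,\rho):s\le t,\ |y-x|\le t-s+\rho\}=\varnothing. \tag{4.3}
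$$

We need two deterministic bounds. Define $\bar\kappa_p$ like $\kappa_p$, with the indicator of the closed unit ball in place of $\varphi$. The corresponding covariance kernel, restricted to $\rho\le\rho_0$, is at most $C|z-z'|^{-\beta}1_{\{|z-z'|\le2\rho_0\}}$. So (4.1) gives, with $\ell=(t-s)^+$,
$$
\int\bar\kappa_p^2\,d\mathfrak m\le C\ell^{2H},\qquad\int_{\{\rho\le\rho_0\}}\bar\kappa_p^2\,d\mathfrak m\le C\rho_0^{\beta'-\beta}. \tag{4.4}
$$
Next, if $|p-p'|\le h$, then $|\mathcal F(G_p-G_{p'})(\xi)|\le C(h\wedge|\xi|^{-1})$. The square of this is bounded both by $Ch^2$ and by $Ch^{2-\beta'}|\xi|^{-\beta'}$. With $\eta=\beta\wedge(\beta'-\beta)$, Plancherel's theorem gives
$$
\rho^{k-\beta}\int|\kappa_p-\kappa_{p'}|^2\,dy\le Ch^{2H}\Big(\frac h\rho\wedge\frac\rho h\Big)^\eta. \tag{4.5}
$$

### 4.1. Increments

Hölder continuity with every exponent below $H$ is known; see [8, 14] for $k=3$. We need moment bounds at the exponent $H$ itself.

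**Proposition 4.1.** *Let $|p-p'|\le h$. The following estimates are uniform in $\Lambda$.*

*(a) We have $\|u^\Lambda(p)-u^\Lambda(p')\|_M\le Ch^H$. The part of this increment that comes from integration over a time interval of length $\tau$ has norm at most $C\tau^{1/2}h^H$.*

*(b) There is $\alpha>0$ such that, for $h\le1$,*
$$
u(p)-u(p')=\int\sigma(u(s,y))(\kappa_p-\kappa_{p'})\,dW+\mathcal R(p,p'),
$$
*where $\|\mathcal R(p,p')\|_2\le Ch^{H+\alpha}$ and $\|\mathcal R(p,p')\|_M\le Ch^H$.*

*(c) If $\Lambda'$ consists of all triples with $s$ in a given interval of length $\tau$, then $\|u^\Lambda(p)-u^{\Lambda\cup\Lambda'}(p)\|_M\le C\tau^{1/2}$.*

*Proof.* (a) Put $Z=\sigma(u^\Lambda)$ and
$$
L(s)=\sup_{z\ne z'}\frac{\|u^\Lambda(s,z)-u^\Lambda(s,z')\|_M}{|z-z'|^H}.
$$
For fixed $(s,y,\rho)$, let $\Psi(z)=(Z(s,z)-Z(s,y))\varphi_\rho(z-y)$, so that
$$
\Phi_p[Z]=Z(s,y)\kappa_p+\int\Psi\,dG_p.
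$$
Considering separately $|z-z'|\ge\rho$ and $|z-z'|<\rho$, we find
$$
\|\Psi(z)-\Psi(z')\|_M\le CL(s)|z-z'|^H\rho^{-k}\big(1_{\{|z-y|\le\rho\}}+1_{\{|z'-y|\le\rho\}}\big).
$$
Write $p=(t,x)$ and $p'=(t',x')$ with $t'\le t$. For $s<t$, put $\ell=t-s$ and $\ell'=(t'-s)^+$. Then
$$
\int\Psi\,d(G_p-G_{p'})=\ell'\int[\Psi(x+\ell\theta)-\Psi(x'+\ell'\theta)]\,G_1(d\theta)+\frac{\ell-\ell'}{\ell}\int\Psi\,dG_p.
$$
Since $Z$ is bounded, this gives
$$
\Big\|\int\Psi\,d(G_p-G_{p'})\Big\|_M\le CL(s)h^H(\bar\kappa_p+\bar\kappa_{p'})+C(1\wedge h/\ell)\,\bar\kappa_p. \tag{4.6}
$$
By (4.4), the square of the last term has $\mathfrak m$-integral at most $Ch^{2H}(1\wedge h/\ell)^\beta$. Using also (4.5), we obtain
$$
\int\|\Phi_p[Z]-\Phi_{p'}[Z]\|_M^2\,d\mathfrak m\le C(1+L(s)^2)h^{2H}.
$$
The same identity, with $b(u^\Lambda(s,\cdot))$ in place of $\Psi$, bounds the increment of the drift integrand by $C(1+L(s))h^H$.

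For $t=t'$, these bounds give
$$
L(t)^2\le C+C\int_0^tL(s)^2ds. \tag{4.7}
$$
The same inequality links consecutive Picard iterates started from zero. Their seminorms, and hence $L$, are therefore uniformly bounded. Both assertions of (a) follow.

(b) The $L^M$ bound follows from (a) and (4.5). For the $L^2$ bound, we treat three contributions.

By (4.4) and (4.6), the scales $\rho\le\sqrt h$ contribute to $\|\mathcal R\|_2^2$ at most
$$
Ch^{2H}\Big[h^{(\beta'-\beta)/2}+\int_0^T(1\wedge h/\ell)^\beta d\ell\Big].
$$

For $\rho>\sqrt h$, let $Z$ be an entry of $\sigma(u)$ and let $\Theta=G_p-G_{p'}$. Then
$$
E\int|\Phi_p[Z]-\Phi_{p'}[Z]|^2dy=\iint E[Z(s,z)Z(s,z')]\,(\varphi_\rho*\varphi_\rho)(z-z')\,\Theta(dz)\Theta(dz').
$$
By stationarity, the integrand is a continuous positive definite function of $z-z'$. Its value at $0$ is at most $C\rho^{-k}$. Bochner's theorem bounds the double integral by $C\rho^{-k}\|\mathcal F\Theta\|_\infty^2\le C\rho^{-k}h^2$. These scales therefore contribute at most $Ch^{2-\beta/2}=Ch^{2H+\beta/2}$. By (4.5), the same bound holds for their contribution to the stochastic integral in (b).

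Finally, stationarity and Bochner's theorem give $\|\int b(u(s,z))\,\Theta(dz)\|_2\le Ch$. Since $H<1$, this proves (b).

(c) By (4.4), the noise in $\Lambda'$ contributes at most $C\tau$ directly to the squared norm. The Lipschitz property and Gronwall's lemma give the result. ∎

### 4.2. Two splittings

The first splitting uses the most recent noise. For $p=(t,x)\in\mathcal T$ and $0<\tau\le t_0/2$, let $\mathcal H_\tau$ be generated by $W$ outside the time interval $[t-\tau,t]$.

**Proposition 4.2.** *The vector $u(p)$ splits at scale $\tau^{H+1/2}$ relative to $\mathcal H_\tau$. The term $Y$ is the part of (4.2) that comes from $s\le t-\tau$. Moreover, for every probability density $f$ and every $\mathcal H_\tau$-measurable $w\ge0$,*
$$
E[w\,f(u(p))]\le C\tau^{-2d}\|w\|_2. \tag{4.8}
$$
*The vectors $u(p)$, $p\in\mathcal T$, have continuous, uniformly bounded densities.*

*Proof.* For $s\in[t-\tau,t]$, let $U(s)$ be the part of $u(s,x)$ that comes from integration over $[0,t-\tau]$. Set
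$$
\Xi=\int_{\{t-\tau\le s\le t\}}\sigma(U(s))\,\kappa_p\,dW.
$$
Given $\mathcal H_\tau$, this vector is centered Gaussian. By (H) and (4.1), its covariance is comparable to $\tau^{2H+1}\mathrm{Id}$.

For $|z-x|\le\tau$, Proposition 4.1(a) and (4.4) give
$$
\|u(s,z)-U(s)\|_M\le\|u(s,z)-u(s,x)\|_M+\|u(s,x)-U(s)\|_M\le C\tau^H.
$$
Hence $\|R\|_M\le C(\tau^{2H+1/2}+\tau^2)$, which proves the splitting.

Since $\mathcal H_\tau\subset\mathcal H_{\tau'}$ for $\tau'\le\tau$, the splittings at all smaller scales remain valid under $\mathbf Q=(w/\|w\|_2)\cdot P$. Indeed, $\|R\|_{L^M(\mathbf Q)}\le\|R\|_{2M}$. Proposition 3.1 now gives (4.8). Taking $w=1$ and $\tau=t_0/2$ gives the last assertion. ∎

The second splitting has the full size $r^H$ of an increment.

**Proposition 4.3.** *Let $e=(e_0,\bar e)\in\mathbb R\times\mathbb R^k$ be a unit vector with $e_0\le0$. For $q\in\mathcal T$ and $r\in\,]0,1]$, there is a splitting*
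$$
u(q)=Y_r(q)+\Xi_r(q)+R_r(q)
$$
*at scale $r^H$, relative to a $\sigma$-field with respect to which $u(p)$ is measurable whenever $p\in q+\mathcal C_e$ and $|p-q|\ge r$. The constants do not depend on $e$.*

*Proof.* Write $q=(t,x)$ and $\bar r=t_0r/8$. Choose a unit vector $\omega\in\mathbb R^k$ with $\omega\cdot\bar e=-|\bar e|$. Let $\Lambda=\Lambda(q,r)$ be the set of triples $(s,y,\rho)$ such that
$$
s\le\frac{t_0}2,\qquad\frac{\bar r}2\le\rho\le\bar r,\qquad\big||y-x|-(t-s)\big|\le\bar r,\qquad\Big|\frac{y-x}{|y-x|}-\omega\Big|\le\frac18.
$$
Let $\mathcal G$ be generated by $1_{\Lambda^c}W$, and define
$$
Y_r(q)=u^\Lambda(q),\qquad\Xi_r(q)=\int_\Lambda\sigma(u^\Lambda(s,y))\,\kappa_q\,dW. \tag{4.9}
$$
The process $q\mapsto Y_r(q)$ is continuous in probability, and we take a measurable version.

*Step 1. Measurability.* Let $p=q+a$, where $a=(a_0,\bar a)\in\mathcal C_e$ and $|a|\ge r$. Take $(s,y,\rho)\in\Lambda$ and put $\theta=(y-x)/|y-x|$. Since $e_0+\omega\cdot\bar e\le-1$, we have $a_0+\theta\cdot\bar a\le-|a|/2$. Hence
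$$
|y-x-\bar a|\ge|y-x|-\theta\cdot\bar a\ge t+a_0-s-\bar r+\frac r2>t+a_0-s+\rho.
$$
By (4.3), $u(p)=u^\Lambda(p)$, and this is $\mathcal G$-measurable.

*Step 2. Kernel estimates.* The explicit form of $G$ gives
$$
G(\ell,B_\rho(y))\le C\rho^{(k+1)/2}(\ell\vee\rho)^{-(k-1)/2}. \tag{4.10}
$$
It also gives $G(\ell,B_{\rho/2}(y))\ge c\rho^{(k+1)/2}$ when $\ell\in[t_0/2,T]$, $\rho\le\ell$ and $\big||y|-\ell\big|\le\rho/4$. Therefore $\int_\Lambda\kappa_q^2\,ds\,d\mathfrak m$ is comparable to
$$
r^{-(k-1)}\cdot r\cdot r^{k-\beta}=r^{2H}.
$$
By (H), $\Xi_r(q)$ has the required conditional law.

We next estimate the effect of $\Lambda$ at a point $p=(t',x')$ in the backward cone of $q$, that is, with $|x'-x|\le\ell_0:=t-t'$. Fix $s\le t'$ and put $\ell=t'-s$. A triple $(s,y,\rho)\in\Lambda$ in the support of $\kappa_p$ satisfies
$$
|y-x'|\le\ell+\bar r,\qquad|y-x|\ge\ell+\ell_0-\bar r.
$$
Write $y-x'=a_1\theta$ and $x'-x=a_2\theta'$, with unit vectors $\theta,\theta'$ and $a_1,a_2\ge0$. The triangle inequality gives
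$$
|a_1-\ell|\le\bar r,\qquad a_2\ge\ell_0-2\bar r. \tag{4.11}
$$
If $\ell,\ell_0\ge4\bar r$, we also have
$$
a_1a_2|\theta-\theta'|^2=(a_1+a_2)^2-|y-x|^2\le4T\bar r,
$$
so that $|\theta-\theta'|^2\le Cr/(\ell\ell_0)$. This last bound is trivial if $\ell$ or $\ell_0$ is smaller than $4\bar r$.

The admissible $y$ thus fill a volume of at most
$$
Cr(\ell\vee r)^{k-1}\Big(1\wedge\frac r{\ell\ell_0}\Big)^{(k-1)/2}.
$$
Using (4.10) and integrating in $s$ and $\rho$, we get
$$
\int_\Lambda\kappa_p^2\,ds\,d\mathfrak m\le\begin{cases}Cr^{2H},&k=1,\\ Cr^{2H}(r/\ell_0)^{1/2},&k=2,3.\end{cases} \tag{4.12}
$$

*Step 3. The remainder.* For $p$ as in Step 2, write
$$
u(p)-u^\Lambda(p)=\int_\Lambda\Phi_p[\sigma(u^\Lambda)]\,dW+\mathcal S(p),
$$
where
$$
\mathcal S(p)=\int\Phi_p[\sigma(u)-\sigma(u^\Lambda)]\,dW+\int ds\int\big(b(u)-b(u^\Lambda)\big)\,dG_p.
$$
Let $\psi(s)=\sup_{|z-x|\le t-s}\|u(s,z)-u^\Lambda(s,z)\|_M^2$. Then $\|\mathcal S(p)\|_M^2\le C\int_0^{t'}\psi(s)\,ds$.

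If $k\ge2$, then (4.12) gives
$$
\psi(t')\le Cr^{2H+1/2}(t-t')^{-1/2}+C\int_0^{t'}\psi(s)\,ds.
$$
Gronwall's lemma yields $\|\mathcal S(q)\|_M^2\le C\int_0^t\psi(s)\,ds\le Cr^{2H+1/2}$.

If $k=1$, Gronwall's lemma gives $\psi\le Cr^{2H}$. By (4.3) and the argument for (4.11), each time section of $u-u^\Lambda$ in the backward cone of $q$ is supported in two intervals of length $2\bar r$. The double integral of $|z-z'|^{-\beta}$ over their union is at most $Cr^{2-\beta}$. Hence $\|\mathcal S(q)\|_M^2\le Cr^{4H}$.

Finally, Proposition 4.1(a) shows that
$$
\Big\|\int_\Lambda\Phi_q[\sigma(u^\Lambda)]\,dW-\Xi_r(q)\Big\|_M\le Cr^H\Big(\int_\Lambda\kappa_q^2\,ds\,d\mathfrak m\Big)^{1/2}\le C r^{2H}.
$$
Thus $\|R_r(q)\|_M\le Cr^{H(1+1/4)}$. ∎

### 4.3. Estimates under weighted measures

Fix $p=(t,x)\in\mathcal T$ and a probability density $f$. Let $P_{p,f}=f(u(p))\cdot P$, which has bounded mass by Proposition 4.2. Let $\Delta_\tau(X)$ denote the distance in $L^M(P)$ from $X$ to the $\mathcal H_\tau$-measurable variables.

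**Lemma 4.4.** *Let $0<a\le a'$ and $\eta'>0$. Suppose that $\|X\|_M\le C_Ma$ and $\Delta_\tau(X)\le C_Ma'\tau^{\eta'}$ for all $M$ and all $\tau\le t_0/2$. Then, for every $\vartheta\in\,]0,1[$,*
$$
\|X\|_{L^M(P_{p,f})}\le Ca^{1-\vartheta}(a')^\vartheta,
$$
*uniformly in $p$ and $f$.*

*Proof.* It suffices to consider $M>2d/(\vartheta\eta')$. Let $\tau_j=2^{-j-1}t_0$. Since $\Delta_\tau(X)\le\|X\|_M$, there are $\mathcal H_{\tau_j}$-measurable variables $X_j$ with
$$
\|X-X_j\|_{2M}\le Ca^{1-\vartheta}(a')^\vartheta\tau_j^{\vartheta\eta'}.
$$
In particular, $X_j\to X$ almost surely. Apply (4.8) with $w=|X_{j+1}-X_j|^M$ to get
$$
\|X_{j+1}-X_j\|_{L^M(P_{p,f})}\le Ca^{1-\vartheta}(a')^\vartheta\tau_j^{\vartheta\eta'-2d/M}.
$$
These bounds are summable. The term $X_0$ is estimated in the same way. ∎

**Proposition 4.5.** *The following estimates hold uniformly in $p$, $f$ and $e$.*

*(a) For $q,q'\in B_r(p)\cap\mathcal T$, we have $\|u(q)-u(q')\|_{L^M(P_{p,f})}\le Cr^{H/2}|q-q'|^{H/2}$.*

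*(b) For $q\in\mathcal T$ and $r\le1$, we have $\|R_r(q)\|_{L^M(P_{p,f})}\le Cr^{H(1+1/8)}$.*

*(c) Let $S$ be a finite nonempty set of integers $n$ with $3r_n\le1$. For $n\in S$, let $\lambda_n$ be a probability measure on $B_{3r_n}(p)\cap\mathcal T$, and put*
$$
\xi_n=2^n\int|Y_{r_n}(q)-u(p)|\,\lambda_n(dq).
$$
*There are constants $K$ and $C$, independent of $S$ and of the $\lambda_n$, such that*
$$
P_{p,f}\Big\{\sum_{n\in S}\xi_n>K|S|\Big\}\le C|S|^{-8}.
$$

*Proof.* (a) We can approximate $u(q)-u(q')$ either by stopping the integrals at time $t-\tau$, or by switching off the noise on $[t-\tau,t]$. Proposition 4.1(a) and (c) give
$$
\Delta_\tau(u(q)-u(q'))\le C\min\{r^H(\tau+r)^{1/2},\tau^{1/2}\}\le Cr^H\tau^{1/8}. \tag{4.13}
$$
For the last inequality, use the first bound when $\tau\ge r^4$ and the second otherwise. Now apply Lemma 4.4 with $a=|q-q'|^H$, $a'=(2r)^H$ and $\vartheta=1/2$.

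(b) The vector $\Xi_r(q)$ is $\mathcal F_{t_0/2}$-measurable, hence $\mathcal H_\tau$-measurable. Applying Proposition 4.1(c) to $u$ and to $u^{\Lambda(q,r)}$, we obtain
$$
\Delta_\tau(R_r(q))\le C\min\{r^{5H/4},\tau^{1/2}\}\le Cr^H\tau^{1/10}. \tag{4.14}
$$
Apply Lemma 4.4 with $a=r^{5H/4}$, $a'=r^H$ and $\vartheta=1/2$.

(c) We first work under $P$. For $q\in B_{3r_n}(p)\cap\mathcal T$, Proposition 4.1(b) gives
$$
2^n(Y_{r_n}(q)-u(p))=X_n(q)+2^n\big(\mathcal R(q,p)-R_{r_n}(q)\big), \tag{4.15}
$$
where
$$
X_n(q)=2^n\Big(\int\sigma(u(s,y))(\kappa_q-\kappa_p)\,dW-\Xi_{r_n}(q)\Big).
$$
Fix points $q_n\in B_{3r_n}(p)\cap\mathcal T$ for $n\in S$. The integrand of $X_n(q_n)$ is bounded by the deterministic function
$$
\psi_n=C2^n\big(|\kappa_{q_n}-\kappa_p|+\kappa_{q_n}1_{\Lambda(q_n,r_n)}\big).
$$
By (4.5) and (4.10),
$$
N_n(\rho):=\Big(\rho^{k-\beta}\iint\psi_n^2\,ds\,dy\Big)^{1/2}\le C\Big(\frac{r_n}\rho\wedge\frac\rho{r_n}\Big)^{\eta/2}.
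$$
Thus $\sum_nN_n(\rho)\le C$ and $\int N_n(\rho)\,d\rho/\rho\le C$. It follows that
$$
\int\Big(\sum_{n\in S}\psi_n\Big)^2ds\,d\mathfrak m\le\int\Big(\sum_{n\in S}N_n(\rho)\Big)^2\frac{d\rho}\rho\le C|S|.
$$

For any choice of $\iota_n\in\{-1,1\}^d$, the sum $\sum_n\iota_n\cdot X_n(q_n)$ is therefore the terminal value of a continuous martingale with quadratic variation at most $C|S|$. Its exponential has mean at most $e^{C|S|}$. Summing over the signs gives
$$
E\exp\Big(\sum_{n\in S}|X_n(q_n)|\Big)\le e^{K_0|S|}.
$$
By Jensen's inequality, the same bound holds with $|X_n(q_n)|$ replaced by $\int|X_n|\,d\lambda_n$.

By interpolation between $L^2$ and $L^{2M}$, the last term in (4.15) has $L^M$ norm at most $Cr_n^{\alpha_M}$, for some $\alpha_M>0$ depending on $M$. This is summable in $n$. Consequently,
$$
X=\Big(|S|^{-1}\sum_{n\in S}\xi_n-K_0\Big)^+\quad\text{satisfies}\quad\|X\|_M\le C/|S|.
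$$

Now write $Y_{r_n}(q)-u(p)=u(q)-u(p)-\Xi_{r_n}(q)-R_{r_n}(q)$. By (4.13) and (4.14), $\Delta_\tau(\xi_n)\le C\tau^{1/10}$, and hence $\Delta_\tau(X)\le C\tau^{1/10}$. Lemma 4.4 gives $\|X\|_{L^{16}(P_{p,f})}\le C|S|^{-1/2}$. Markov's inequality proves (c) with $K=K_0+1$. ∎

### 4.4. Densities

**Proposition 4.6.** *Let $I\subset\mathcal T$ be compact and let $N>0$.*

*(a) For distinct $p,q\in I$ and Borel functions $f_1,f_2\ge0$,*
$$
E[f_1(u(p))f_2(u(q))]\le C\iint\frac{f_1(z_1)f_2(z_2)}{(|p-q|^H+|z_1-z_2|)^d}\,dz_1dz_2.
$$

*(b) The densities of $u(p)$, $p\in\mathcal T$, have a common positive lower bound on $[-N,N]^d$.*

*Proof.* (a) By symmetry, we may assume that $p$ is not later than $q$. Put $e=(p-q)/|p-q|$ and $\varepsilon=(|p-q|\wedge1)^H$. Let $f$ be a probability density supported in a ball $B_\varepsilon(z)$.

By Propositions 4.3 and 4.5(b), $u(q)$ splits under $P_{p,f}$ at every scale $\varepsilon'\le\varepsilon$, with $\alpha=1/8$. By Proposition 4.5(a), the first terms of these splittings satisfy $\|Y-z\|_{L^M(P_{p,f})}\le C\varepsilon$.

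Let $g$ be the density of $u(q)$ under $P_{p,f}$. For $z'\in\mathbb R^d$, put $\lambda=1+|z'-z|/\varepsilon$. Proposition 3.1 gives
$$
\begin{aligned}
g(z')&\le C(\varepsilon')^{-d}\int e^{-c|z'-Y|^2/\varepsilon^2}dP_{p,f}+C(\varepsilon')^{1/32}\varepsilon^{-d}\\
&\le C(\varepsilon')^{-d}\lambda^{-M}+C(\varepsilon')^{1/32}\varepsilon^{-d}.
\end{aligned}
$$
Choosing $\varepsilon'=\varepsilon\lambda^{-32d}$ and $M=32d^2+d$, we get
$$
g(z')\le C(\varepsilon+|z'-z|)^{-d}.
$$
This proves (a) when $f_1=f$. The general case follows by partitioning $\mathbb R^d$ into sets of diameter less than $\varepsilon$ and using monotone convergence.

(b) Fix $p=(t,x)\in\mathcal T$ and $z\in[-N,N]^d$. We steer the solution toward $z$ shortly before time $t$.

*Step 1. A change of measure.* Choose an integer $j_0$ with $j_0H/2\ge H+1/2$. For small $\tau$, put
$$
\varepsilon=\tau^{H+1/2},\qquad s_j=t-(j_0+1-j)\tau,\quad0\le j\le j_0.
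$$
Let $Y^j$ be the part of (4.2) that comes from $s\le s_j$. Choose $L_0\ge1$, independently of $p$, $z$ and $\tau$, such that $P\{|z-Y^0|>L_0\}\le1/8$. Let $\pi$ be the projection onto the closed ball of radius $L_0$ centered at $0$. Define
$$
\zeta(s)=\frac{\sigma(u(s,x))^{-1}\,\pi(z-Y^j)}{\tau(t-s)},\qquad s_j<s\le s_{j+1},\quad j<j_0,
$$
and let $\zeta=0$ at all other times.

Let $\chi_0(y,\rho)=c\,1_{\{|y-x|\le T+2,\ 1\le\rho\le2\}}$. For a suitable $c$, the bounded Lipschitz function
$$
\chi(y')=\int\varphi_\rho(y'-y)\chi_0(y,\rho)\,d\mathfrak m
$$
equals $1$ on $B_T(x)$. By Girsanov's theorem, there is a probability measure $\tilde P=\mathcal L\cdot P$ under which $W-\zeta\chi_0\,ds\,d\mathfrak m$ is a white noise. The density $\mathcal L$ is $\mathcal F_{t-\tau}$-measurable. Since $\zeta$ is bounded, $E\mathcal L^2\le C(\tau)$, uniformly in $p$ and $z$.

Under $\tilde P$, the equation has the additional drift $\sigma(u)\zeta(s)\chi$. We have $(t-s)|\zeta(s)|\le C/\tau$, and $\zeta$ is supported in an interval of length $j_0\tau$. For $t'\le t$, the Cauchy–Schwarz inequality shows that this drift adds at most
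$$
\frac C\tau\int_{[s_0,s_{j_0}]\cap[0,t']}(1+L(s)^2)\,ds
$$
to the bound (4.7) for $L(t')^2$. It adds only a constant to the moment estimate.

The moment bounds and the spatial increment bounds therefore hold under $\tilde P$, up to time $t$, with constants independent of $\tau$. Since $\zeta=0$ after time $t-\tau$, the proof of Proposition 4.2 applies under $\tilde P$. Thus $u(p)$ splits under $\tilde P$ at all scales at most $\varepsilon$, with constants independent of $\tau$.

*Step 2. The effect of the drift.* The measure $G_p(s,\cdot)$ has mass $t-s$. Hence
$$
Y^{j+1}=Y^j+(\mathrm{Id}+A_j)\,\pi(z-Y^j)+V_j,
$$
where
$$
A_j=\int_{s_j}^{s_{j+1}}\frac{ds}{\tau(t-s)}\int[\sigma(u(s,y))-\sigma(u(s,x))]\,\sigma(u(s,x))^{-1}\,G_p(s,dy),
$$
and $V_j$ is the contribution of the new white noise and of $b$. In $L^2(\tilde P)$, the norms of $A_j$ and $V_j$ are at most $C\tau^H$ and $C\varepsilon$, respectively.

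For small $\tau$, the inequalities
$$
|z-Y^0|\le L_0,\qquad\|A_j\|\le\tau^{H/2},\qquad|V_j|\le C\varepsilon\qquad(j<j_0)
$$
therefore hold together with $\tilde P$-probability at least $1/2$. On this event, induction shows that
$$
|z-Y^{j+1}|\le\tau^{H/2}|z-Y^j|+C\varepsilon\le L_0.
$$
By the choice of $j_0$, it follows that $|z-Y^{j_0}|\le C_1\varepsilon$, with $C_1$ independent of $\tau$.

*Step 3. Conclusion.* The event
$$
B=\{|z-Y^{j_0}|\le C_1\varepsilon,\ \mathcal L\le4C(\tau)\}
$$
belongs to $\mathcal F_{t-\tau}$, and $\tilde P(B)\ge1/4$. Apply Proposition 3.1 to $\mathbf Q=1_B\cdot\tilde P$. At scale $\varepsilon$ we have $Y=Y^{j_0}$, so the density of $u(p)$ under $\mathbf Q$ satisfies
$$
g(z)\ge(c-C\varepsilon^{\alpha/4})\,\varepsilon^{-d}.
$$
Fix $\tau$ so small that the first factor is at least $c/2$. Since $\mathbf Q\le4C(\tau)P$ and both densities are continuous, (b) follows. ∎

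## 5. Hitting probabilities for the stochastic wave equation: the nonlinear case

Let $\Pi$ be an affine subspace of $\mathbb R\times\mathbb R^k$ of dimension $m\ge1$. Let $I\subset\Pi\cap(]0,\infty[\,\times\mathbb R^k)$ be compact, with positive $m$-dimensional Lebesgue measure. The three cases considered in [9] are the whole of space-time ($m=k+1$), a fixed time ($m=k$) and a fixed spatial position ($m=1$). Characteristic lines and planes are also allowed here.

We identify $\Pi$ isometrically with $\mathbb R^m$. We choose $t_0$, $T$ and a bounded open neighborhood $O$ of $I$ in $\Pi$ such that $O\subset\mathcal T$, and we let $v$ be the restriction of $u$ to $O$.

**Theorem 5.1.** *Assume (H) and fix $N>0$. There is $c>0$ such that, for every Borel set $A\subset[-N,N]^d$,*
$$
P\{u(I)\cap A\ne\varnothing\}\ge c\operatorname{Cap}_{d-2m/(2-\beta)}(A).
$$

*Proof.* Proposition 4.6 verifies both hypotheses of Theorem 2.1, with $H=(2-\beta)/2$. ∎

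**Theorem 5.2.** *Assume (H). There is $C<\infty$ such that, for every Borel set $A\subset\mathbb R^d$,*
$$
P\{u(I)\cap A\ne\varnothing\}\le C\operatorname{Cap}_{d-2m/(2-\beta)}(A).
$$

*Proof.* Choose a unit vector $e$ parallel to $\Pi$ whose time component is nonpositive. Hypothesis (1) of Theorem 2.3 follows from Proposition 4.2, and hypothesis (2) from Proposition 4.3. Hypothesis (3) follows from Proposition 4.5(a) and (c), with $\lambda_n$ the uniform measure on $B_{3r_n}(p)\cap\Pi$. ∎

Taking $m=k+1$ gives (1.2). We call a set $A$ *polar* if, almost surely, $u(t,x)\notin A$ for all $t>0$ and $x\in\mathbb R^k$.

**Corollary 5.3.** *Assume (H), and put $d_*=2(k+1)/(2-\beta)$.*

1. *A Borel set $A$ is polar if and only if $\operatorname{Cap}_{d-d_*}(A)=0$.*
2. *If $d\ge d_*$, every Borel set of $\sigma$-finite $(d-d_*)$-dimensional Hausdorff measure is polar. If $d<d_*$, no point is polar.*
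3. *If $d=d_*$ and $m=k+1$, then $P\{u(I)\cap B_\varepsilon(z)\ne\varnothing\}$ is comparable to $1/\log(1/\varepsilon)$ for $\varepsilon\le1/2$, locally uniformly in $z$.*

*Proof.* For (1), exhaust the parameter space and the state space by compact sets. For (2), recall that a set of finite $\gamma$-dimensional Hausdorff measure has zero $\gamma$-capacity. This is [19, Theorem 8.7] for $\gamma>0$, and it is immediate for $\gamma=0$. For $\gamma<0$, points have capacity $1$. For (3), note that $\operatorname{Cap}_0(B_\varepsilon(z))$ is comparable to $1/\log(1/\varepsilon)$. ∎

Since the same set function appears in both theorems, they can be iterated by the intersection-equivalence method of Peres [21].

**Corollary 5.4.** *Let $u_1,\dots,u_j$ be independent copies of $u$, and suppose that $\gamma=d-2m/(2-\beta)>0$. For Borel sets $A\subset[-N,N]^d$,*
$$
c\operatorname{Cap}_{j\gamma}(A)\le P\{u_1(I)\cap\dots\cap u_j(I)\cap A\ne\varnothing\}\le C\operatorname{Cap}_{j\gamma}(A).
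$$
*In particular, the $j$ ranges have a common point with positive probability if and only if $j\gamma<d$.*

*Proof.* For $a>0$, retain each dyadic cube independently with probability $2^{-a}$. Let $\Gamma_a$ be the set of points $z$ such that $D_n(z)$ is retained for every $n\ge1$. By Lyons's theorem [18] and the equivalence of dyadic and Riesz capacities [20], $P\{\Gamma_a\cap B\ne\varnothing\}$ is comparable to $\operatorname{Cap}_a(B)$, uniformly over Borel sets $B\subset[-N,N]^d$.

Condition on all but one of the random sets. Theorems 5.1 and 5.2 then allow us to replace the ranges, one at a time, by independent copies of $\Gamma_\gamma$. Each replacement changes the probability by at most a constant factor. The intersection of the $j$ copies has the law of $\Gamma_{j\gamma}$, which gives the estimate. The last assertion follows because a cube has positive $a$-capacity exactly when $a<d$. ∎

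## References

[1] Biermé, H., Lacaux, C. and Xiao, Y. (2009). Hitting probabilities and the Hausdorff dimension of the inverse images of anisotropic Gaussian random fields. *Bull. London Math. Soc.* **41** 253–273.

[2] Dalang, R.C. (1999). Extending the martingale measure stochastic integral with applications to spatially homogeneous s.p.d.e.'s. *Electron. J. Probab.* **4**, no. 6.

[3] Dalang, R.C., Khoshnevisan, D. and Nualart, E. (2009). Hitting probabilities for systems of non-linear stochastic heat equations with multiplicative noise. *Probab. Theory Related Fields* **144** 371–427.

[4] Dalang, R.C., Mueller, C. and Xiao, Y. (2017). Polarity of points for Gaussian random fields. *Ann. Probab.* **45** 4700–4751.

[5] Dalang, R.C., Nualart, D. and Pu, F. (2025). Sharp upper bounds on hitting probabilities for the solution to the stochastic heat equation on the line. arXiv:2508.11859.

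[6] Dalang, R.C. and Nualart, E. (2004). Potential theory for hyperbolic SPDEs. *Ann. Probab.* **32** 2099–2148.

[7] Dalang, R.C. and Pu, F. (2018). Optimal lower bounds on hitting probabilities for non-linear systems of stochastic fractional heat equations. arXiv:1810.05386.

[8] Dalang, R.C. and Sanz-Solé, M. (2009). Hölder–Sobolev regularity of the solution to the stochastic wave equation in dimension three. *Mem. Amer. Math. Soc.* **199**, no. 931.

[9] Dalang, R.C. and Sanz-Solé, M. (2010). Criteria for hitting probabilities with applications to systems of stochastic wave equations. *Bernoulli* **16** 1343–1368.

[10] Dalang, R.C. and Sanz-Solé, M. (2015). Hitting probabilities for nonlinear systems of stochastic waves. *Mem. Amer. Math. Soc.* **237**, no. 1120.

[11] Debussche, A. and Romito, M. (2014). Existence of densities for the 3D Navier–Stokes equations driven by Gaussian noise. *Probab. Theory Related Fields* **158** 575–596.

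[12] Fournier, N. and Printems, J. (2010). Absolute continuity for some one-dimensional processes. *Bernoulli* **16** 343–360.

[13] Hakiki, Y., Lee, C.Y. and Xiao, Y. (2026). Polarity of points for Gaussian random fields in critical dimension. arXiv:2604.08129.

[14] Hu, Y., Huang, J. and Nualart, D. (2014). On Hölder continuity of the solution of stochastic wave equations in dimension three. *Stoch. Partial Differ. Equ. Anal. Comput.* **2** 353–407.

[15] Kakutani, S. (1944). Two-dimensional Brownian motion and harmonic functions. *Proc. Imp. Acad. Tokyo* **20** 706–714.

[16] Khoshnevisan, D. and Shi, Z. (1999). Brownian sheet and capacity. *Ann. Probab.* **27** 1135–1159.

[17] Lee, C.Y. and Xiao, Y. (2019). Local nondeterminism and the exact modulus of continuity for stochastic wave equation. *Electron. Commun. Probab.* **24**, no. 52.

[18] Lyons, R. (1992). Random walks, capacity and percolation on trees. *Ann. Probab.* **20** 2043–2088.

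[19] Mattila, P. (1995). *Geometry of Sets and Measures in Euclidean Spaces.* Cambridge Univ. Press.

[20] Pemantle, R. and Peres, Y. (1995). Galton–Watson trees with the same mean have the same polar sets. *Ann. Probab.* **23** 1102–1124.

[21] Peres, Y. (1996). Intersection-equivalence of Brownian paths and certain branching processes. *Comm. Math. Phys.* **177** 417–434.

[22] Sanz-Solé, M. and Süß, A. (2015). Absolute continuity for SPDEs with irregular fundamental solution. *Electron. Commun. Probab.* **20**, no. 14.

[23] Talagrand, M. (1998). Multiple points of trajectories of multiparameter fractional Brownian motion. *Probab. Theory Related Fields* **112** 545–563.
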